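\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1}: \textit{#2}}

\begin{document}

\title[Ginzburg-Landau critical points on simply connected domains]{Critical points of the Ginzburg-Landau energy with arbitrarily many vortices on simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bethuel, Brezis and H\'elein proved that on a smooth starshaped planar domain, the critical points of the Ginzburg-Landau energy with fixed Dirichlet data have bounded potential energy and boundedly many vortices. Whether simple connectedness is enough has remained open. We show that it is not. There are smooth simply connected domains on which the number of vortices is unbounded, both for the constant boundary data $1$ and for the tangent vector field of the boundary. Such domains are dense for the uniform topology. An analytic domain is a $C^1$ limit of them exactly when it carries no expanding, outward pointing conformal vector field.
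\end{abstract}

\maketitle

Let $\Omega\subset\C$ be a smooth bounded domain and let $g:\partial\Omega\to\Sp$ be smooth. The critical points of
$$E_\eps(u)=\frac12\int_\Omega|\nabla u|^2+\frac1{4\eps^2}\int_\Omega(1-|u|^2)^2$$
with Dirichlet data $g$ are the solutions of
\begin{equation}\label{GL}
-\Delta u=\eps^{-2}(1-|u|^2)u\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega .
\end{equation}
Their asymptotic analysis by Bethuel, Brezis and H\'elein (BBH) rests on the estimate
\begin{equation}\label{bound}
\frac1{\eps^2}\int_\Omega(1-|u|^2)^2\le C(\Omega,g)\quad\text{for all $\eps$ and all solutions of \eqref{GL}},
\end{equation}
which they obtain from the Pohozaev identity when $\Omega$ is starshaped. They deduce that the energy is $O(|\ln\eps|)$, that the number of vortices is bounded, and that solutions subconverge to harmonic maps with finitely many singularities \cite[Chapter X]{BBH}.

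Since then it has been asked whether ``starshaped'' can be replaced by ``simply connected''. For minimizers the answer is positive, by the work of Struwe \cite{Struwe} and of del Pino and Felmer \cite{dPF}. Laurain and Petrides \cite{LP} extended this to quasidisks and $H^{1/2}$ data, and used the data $g=\tau$, the unit tangent vector field of $\partial\Omega$, to select an optimal moving frame. These arguments compare energies and say nothing about the other solutions. For general critical points the problem is recorded as open by Mironescu and Shafrir \cite[Section 1]{MS}. We answer it in the negative.

\begin{theo}\label{main}
There is a bounded simply connected domain $\Omega$ with $C^\infty$ boundary which has the following property. For every $D\in\Z$ and every $N_0$, there are $N\ge N_0$ distinct points $a_k\in\Omega$, integers $d_k$ with $1\le|d_k|\le3$ and, for every small $\eps$, a solution $u_\eps$ of \eqref{GL} with $g=\tau^D$, such that as $\eps\to0$:
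\begin{enumerate}[label=(\roman*)]
\item $u_\eps$ converges in $H^1_{loc}(\overline\Omega\setminus\{a_1,\dots,a_N\})$ to the canonical harmonic map with degrees $d_k$ at the points $a_k$;
\item each $a_k$ is a limit of zeros of $u_\eps$;
\item $\eps^{-2}\int_\Omega(1-|u_\eps|^2)^2\to2\pi\sum d_k^2$ and $E_\eps(u_\eps)=\pi\sum d_k^2\,|\ln\eps|+O(1)$.
\end{enumerate}
Moreover, every smooth bounded simply connected domain is a $C^0$ limit of such domains.
\end{theo}

We call these domains \emph{exceptional}. On an exceptional domain, even for $g\equiv1$, the supremum of the left-hand side of \eqref{bound} over all solutions tends to $+\infty$ as $\eps\to0$. So do the supremum of $E_\eps/|\ln\eps|$ and the number of solutions. On a starshaped domain, the same data allow only the solution $u\equiv1$.

Our second result identifies the geometric condition which is really involved. Let $\nu$ be the outward normal. We say that $\Omega$ is \emph{conformally starshaped} if there is a function $X$, holomorphic near $\overline\Omega$, such that
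\begin{equation}\label{cs}
\Re X'>0\ \text{ on }\overline\Omega,\qquad X\cdot\nu>0\ \text{ on }\partial\Omega .
\end{equation}

\begin{theo}\label{dich}
Let $\Omega$ be bounded by a real analytic Jordan curve.
\begin{enumerate}[label=(\alph*)]
\item If $\Omega$ is conformally starshaped, then \eqref{bound} holds for all smooth data on every smooth domain $C^1$ close to $\Omega$.
\item If it is not, then $\Omega$ is a $C^1$ limit of exceptional domains.
\end{enumerate}
\end{theo}

Part (a) is the classical Pohozaev argument with a conformal vector field, as in the work of Reichel on conformally contractible domains \cite{Reichel}. The new statement is (b). It says that this argument is the only obstruction which survives perturbations of the domain.

Solutions with vortices of degree $\pm1$ near a given nondegenerate critical point of the renormalized energy were constructed in \cite{LL,PR,dPKM}. Our main difficulty comes before that step: we must find such critical points, with arbitrarily many vortices, on one fixed domain. They will contain a few vortices of degrees $-2$ and $3$. We therefore use the recent theorem of del Pino, Liu, Musso, Wei and Yang \cite{dPLMWY} on the nondegeneracy of these vortices, stated as Theorem \ref{nondeg} below. All the other results that we quote are classical.

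\section{Motivations}

This section is an informal guide to the proof. A limit of solutions has the form $\psi/|\psi|$ with $\psi$ meromorphic. Its Hopf differential is a multiple of $q=(d\log\psi)^2$, which has double poles with positive coefficients $\mu_k=d_k^2$. The vortices are in equilibrium when $q$ has no residue in the Euclidean coordinate. If $g\equiv1$, then $q=p\,ds^2$ along $\partial\Omega$ with $p\ge0$, and the residue theorem gives
$$\sum_k\mu_k\Re X'(a_k)+\frac1{2\pi}\int_{\partial\Omega}p\,X\cdot\nu\,ds=0$$
for every holomorphic $X$. Thus \eqref{cs} excludes vortices. Conversely, when \eqref{cs} has no solution, the Hahn-Banach theorem provides positive measures $\mu$ and $p$ satisfying this identity. This is the duality between expansive motions and equilibrium stresses which is used for linkages in \cite{CDR}.

From these measures we build a quadratic differential $q$. It is not a square, so we cut the domain along vertical trajectories issued from its zeros. We then approximate $\lambda\sqrt q$, for $\lambda$ large, by rows of vortices of degree $\pm1$ along the cuts and by vortices of degree comparable to $\lambda$ at the poles. The relation between such rows and trajectories comes from the Heine-Stieltjes theory, see \cite{MFR}.

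Vortices of large degree are not covered by Theorem \ref{nondeg}, so we split them into clusters. Equilibrium clusters with degrees $\pm1$ are given by the Adler-Moser polynomials \cite{AM,LY}. They have many free parameters, and each parameter imposes a condition on the surrounding field. We use instead nested regular polygons around a small core containing the degrees $-2$ and $3$. The core couples the polygons like a Toda chain, and only one extra condition is left, whatever the degree. We build this condition into $q$ from the start. A Baire argument finally gives one domain which works for infinitely many $\lambda$.

\section{Notations and definitions}

\begin{itemize}[label={-}]
\item $\D_r$ is the disk of radius $r$ centered at $0$, and $\D=\D_1$. The space of bounded holomorphic functions on $U$ is $H^\infty(U)$.
\item $\mathcal F$ is the set of smooth embeddings $f:\overline\D\to\C$ which are holomorphic in $\D$. We write $y=f(z)$ and $b=f''/f'$. Two domains are $C^k$ close if they have uniformizations which are close in $C^k(\overline\D)$.
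\item Let $A\subsetneq\Sp$ be a finite union of closed arcs. Then $\mathcal X_A$ is the real Fr\'echet space of functions $\beta\in C^\infty(\overline\D)$ which are holomorphic in $\D$ and real on $A$. For small $\beta$ we define $f_\beta\in\mathcal F$ by $f_\beta'=f'e^\beta$ and $f_\beta(0)=f(0)$.
\item $f$ is \emph{flat on $A$} if $\arg(zf')$ is locally constant on $A$. Then so is $f_\beta$ for $\beta\in\mathcal X_A$.
\end{itemize}
We will use repeatedly that finitely many jets of $\beta\in\mathcal X_A$ at points of $\D$ can be prescribed (Lemma \ref{interp}).

Let $a_k\in\Omega=f(\D)$ be distinct points and let $d_k\ne0$ be integers with $\sum d_k=\deg g$. There is a function $\psi=e^H\prod(y-a_k)^{d_k}$ with $H$ holomorphic and $\psi/|\psi|=g$ on $\partial\Omega$. It is unique up to a positive factor, and $u_*=\psi/|\psi|$ is the canonical harmonic map. Near a vortex $a$ of degree $d$ we write
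$$\psi=c\,(y-a)^de^{h(y-a)},\qquad h(y)=h_1y+h_2y^2+\cdots,$$
and we call $h$ the \emph{field} at this vortex.

\begin{defi}
A vortex is \emph{at rest} if $h_1=0$. An \emph{equilibrium} is a configuration whose vortices are all at rest. It is \emph{nondegenerate} if the map sending the positions to the list of the coefficients $h_1$ has an invertible differential there.
\end{defi}

Equilibria are the critical points of the renormalized energy \cite[Chapter VIII]{BBH}. Both $\psi''/\psi$ and $(\psi'/\psi)^2$ have residue $2dh_1$ at $a$. If $x$ is another local coordinate and $\psi=(x-x_0)^de^{\tilde h(x)}$, then
\begin{equation}\label{change}
y'(x_0)\,h_1=\tilde h'(x_0)-\frac d2\,\frac{y''}{y'}(x_0).
\end{equation}
When $g=\tau^D$ and $a_k=f(z_k)$, we have explicitly
\begin{equation}\label{psi}
\psi\circ f=(if')^D\prod_k\big((z-z_k)(1-\bar z_kz)\big)^{d_k}.
\end{equation}
Keep the $z_k$ fixed and replace $f$ by $f_\beta$, where $\beta=c(z-z_k)^m+\cdots$ near $z_k$ and $m\ge1$. By \eqref{psi}, the coefficients $h_1,\dots,h_{m-1}$ at this vortex do not change, and
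\begin{equation}\label{vary}
h_m\ \text{ is increased by }\ \Big(D-\frac{d_k}{m+1}\Big)\frac{c}{f'(z_k)^m}.
\end{equation}

\begin{defi}
A \emph{stress} is a rational quadratic differential $q=q(z)dz^2$ such that $0<-z^2q(z)<\infty$ on $\Sp$, and whose poles $z_j\in\D$ are double, with positive leading coefficients $\mu_j$. It is \emph{adapted} to $f\in\mathcal F$ if, near each $a_j=f(z_j)$,
$$q=\big(\mu_j(y-a_j)^{-2}+O(y-a_j)\big)\,dy^2 .$$
It is \emph{generic} if its zeros are simple and each zero in $\D$ is joined to $\Sp$ by a vertical trajectory, that is, an arc along which $q<0$. We choose one such arc for each zero, stopped at its first point on $\Sp$, and call it a \emph{leg}.
\end{defi}

A given stress is adapted to $f$ if and only if $b(z_j)$ and $b'(z_j)$ take certain values, which depend continuously on the stress.

Finally, let $U_d=\rho_d(r)e^{id\theta}$ be the radial solution of $-\Delta U=(1-|U|^2)U$ of degree $d$, see \cite{HH,BMR}. We have $\rho_d>0$ for $r>0$, $\rho_d\sim c\,r^{|d|}$ at $0$, and $\int_{\R^2}(1-\rho_d^2)^2=2\pi d^2$. At infinity, $\rho_d=1-\frac{d^2}{2r^2}+O(r^{-4})$, $\rho_d'=O(r^{-3})$ and $\rho_d''=O(r^{-4})$.

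\begin{theo}[{\cite[Chapter 3]{PR} for $|d|=1$, \cite[Theorem 1.1]{dPLMWY} for $|d|=2,3$}]\label{nondeg}
If $1\le|d|\le3$, the bounded solutions on $\R^2$ of
$$L_d\Phi:=-\Delta\Phi-(1-|U_d|^2)\Phi+2(U_d\cdot\Phi)U_d=0$$
are the real linear combinations of $iU_d$, $\partial_1U_d$ and $\partial_2U_d$.
\end{theo}

\section{Proof of Theorem \ref{dich}}

\subsection{The Pohozaev identity}
Let $e_\eps(u)$ be the energy density. For a solution of \eqref{GL}, the tensor
\begin{equation}\label{tensor}
T_{lm}(u)=\partial_lu\cdot\partial_mu-e_\eps(u)\delta_{lm}
\end{equation}
is divergence free. Testing it with a holomorphic $X$ gives
\begin{multline*}
\frac1{2\eps^2}\int_\Omega\Re X'\,(1-|u|^2)^2+\frac12\int_{\partial\Omega}(X\cdot\nu)|\partial_\nu u|^2\\
=\int_{\partial\Omega}\Big(\frac12(X\cdot\nu)|\partial_\tau g|^2-(X\cdot\tau)\,\partial_\nu u\cdot\partial_\tau g\Big).
\end{multline*}
Under \eqref{cs}, Young's inequality yields \eqref{bound}. The same $X$ satisfies \eqref{cs} on all $C^1$ close domains, and (a) follows. The rest of the section proves (b).

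\subsection{Construction of a stress}

\begin{prop}\label{stress}
Let $\Omega$ be analytic and not conformally starshaped. There are $A\subsetneq\Sp$ and $f_0\in\mathcal F$, flat on $A$, with $f_0(\D)$ arbitrarily $C^1$ close to $\Omega$, such that every $f\in\mathcal F$ uniformly close to $f_0$ has an adapted generic stress whose legs end in the interior of $A$.
\end{prop}

\begin{proof}
Let $f$ be a uniformization of $\Omega$. It is univalent near $\overline\D$. We will modify it several times, always by an arbitrarily small amount in $C^1$. For a measure $\mu$ and a holomorphic function $Y$ we set $\ell_\mu(Y)=\int(Y'+bY)\,d\mu$.

\step{1}{Duality.}
If $X\circ f=f'Y$, then $X'\circ f=Y'+bY$, and $X\cdot\nu=|f'|\Re(Y/z)$ on $\Sp$. Hence the pairs $(\Re(Y'+bY),\Re(Y/z))$ form a subspace of $C(\overline\D)\times C(\Sp)$ which misses the open cone of positive pairs. By the Hahn-Banach theorem there are nonnegative measures $\mu$ on $\overline\D$ and $p$ on $\Sp$, not both zero, such that
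\begin{equation}\label{dual}
\Re\ell_\mu(Y)+\int\Re(Y/z)\,dp=0\quad\text{for all $Y$ holomorphic near }\overline\D .
\end{equation}
Taking $Y=f/f'$ shows that $p\neq0$. Taking $Y=c/f'$ shows that $p$ is not a single atom.

If we precompose $f$ with an automorphism $\phi$ of $\D$, then \eqref{dual} holds with $p$ replaced by $|\phi'|\,\phi^*p$. The mass of this measure is $\int\frac{|z-c|^2}{1-|c|^2}\,dp$, where $c=\phi(0)$, and it tends to infinity as $|c|\to1$. Choosing $\phi$ which minimizes it, we may assume that $\int z\,dp=0$.

Let $R>1$ be close to $1$, and let $Y$ be holomorphic near $\overline{\D_R}$. The real part of the holomorphic function $(Y-Y(0))/z+\overline{Y(0)}z/R^2$ has the same integral against $p$ as $\Re(Y/z)$, and it equals $\Re(Y/z)$ on $\partial\D_R$. By the Poisson formula, we may replace $p$ in \eqref{dual} by a measure on $\partial\D_R$ with a continuous positive density. We now replace $f$ by $f(R\,\cdot)$ and rescale. Then $\mu$ has compact support in $\D$, and \eqref{dual} gives
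\begin{gather}
\Re\ell_\mu(Y)=0\quad\text{for }Y\in\mathfrak m:=\{c+isz-\bar cz^2:\ c\in\C,\ s\in\R\},\label{moment}\\
\Re\ell_\mu(Y_\zeta)<0\quad\text{for }\zeta\in\Sp,\qquad Y_\zeta:=z\,\frac{\zeta+z}{\zeta-z}=\frac{2\zeta^2}{\zeta-z}-2\zeta-z.\label{positive}
\end{gather}

\step{2}{Atomic measures.}
For $Y\in\mathfrak m\setminus\{0\}$, the harmonic function $\Re(Y'+bY)$ is not identically zero. Otherwise an infinitesimal rigid motion would be tangent to $f(\Sp)$, so $f$ would be a M\"obius map and $\Omega$ a disk.

A radial mollification of $\mu$ does not change $\ell_\mu$. After it, we cut the support of $\mu$, minus the origin, into small cells. By Carath\'eodory's theorem we replace $\mu$ on each cell by finitely many atoms with the same mass and the same three integrals \eqref{moment}. If the cells are small enough, we obtain $\mu=\sum\mu_j\delta_{z_j}$, with $z_j\ne0$ and $\mu_j>0$, which satisfies \eqref{moment} and \eqref{positive}. The Gram matrix in $L^2(\mu)$ of the three functions above is still invertible. Hence \eqref{moment} is a system of rank $3$ in the masses $\mu_j$.

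For any such atomic measure we set
$$q_\mu(\zeta)=\frac1{2\zeta^2}\Big(\ell_\mu(Y_\zeta)+\overline{\ell_\mu(Y_{1/\bar\zeta})}\Big).$$
Its polar part at $z_j$ is $\mu_j\big((\zeta-z_j)^{-2}+b(z_j)(\zeta-z_j)^{-1}\big)$. This means that $q_\mu=(\mu_j(y-a_j)^{-2}+\kappa_j+O(y-a_j))\,dy^2$ for some $\kappa_j\in\C$. Near the origin,
$$\zeta^2q_\mu(\zeta)=-i\Im\ell_\mu(z)+\zeta\big(\overline{\ell_\mu(z^2)}-\ell_\mu(1)\big)+O(\zeta^2),$$
so $q_\mu$ is regular there exactly when \eqref{moment} holds. Given \eqref{positive}, $q_\mu$ is therefore an adapted stress if and only if
\begin{equation}\label{system}
\text{\eqref{moment} holds and }\kappa_j=0\text{ for all }j .
\end{equation}

\step{3}{We solve \eqref{system} by replacing each atom with a centered hexagon.}
Let $\mathbf x=(x_1,\dots,x_6,m_0,\dots,m_6)\in\C^6\times\R^7$, $x_0=0$ and $\varphi\in H^\infty(\D_2)$. We set
$$\mathcal L_k(\mathbf x,\varphi)=\varphi(x_k)+\sum_{l\ne k}\frac{m_l}{(x_k-x_l)^2},\qquad 0\le k\le6 .$$
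With $\xi=e^{i\pi/3}$, the sums $S_p=\sum_{l=1}^5\xi^{lp}(1-\xi^l)^{-2}$ are given by
$$12\,(S_0,\dots,S_5)=(-5,-35,-5,13,19,13).$$
Thus $\mathcal L(\mathbf x^0,0)=0$ at the point $\mathbf x^0$ with $m_0=5/12$ and $x_k=\xi^k$, $m_k=1$ for $k\ge1$.

We linearize at this point. For $k\ge1$, the quantity $\xi^{2k}\mathcal L_k$ changes as follows.
\begin{itemize}[label={-}]
\item The variation $\dot x_k=\xi^k\xi^{kp}$ changes it by $-2(S_1+\dots+S_p)\xi^{kp}$. This is zero for $p=0$ and nonzero for $1\le p\le5$.
\item The complexified variation $\dot m_k=\xi^{kp}$ changes it by $S_p\xi^{kp}$.
\item The variation $\dot m_0=1$ changes it by $1$.
\end{itemize}
Take $\dot m_k=2\Re(c\,\xi^{2k})$ and move the vertices so that $\mathcal L_1,\dots,\mathcal L_6$ do not change. The mode $p=2$ of this motion has coefficient $c/16$, so $\mathcal L_0$ changes by $6c(1-\frac18)$. Hence the range of $\partial_{\mathbf x}\mathcal L$ is the real hyperplane $\Im\sum_{k\ge1}\xi^{2k}\mathcal L_k=0$.

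We restrict $\mathbf x-\mathbf x^0$ to a complement of the kernel which is invariant under the dihedral group. The implicit function theorem gives real analytic maps $\mathbf x(\varphi)$ and $B(\varphi)\in\R$ such that
$$\mathcal L_0=0,\qquad\mathcal L_k=iB\,\xi^{-2k}\quad(k\ge1).$$
The function $B$ is invariant under $\varphi\mapsto\xi^2\varphi(\xi\,\cdot)$ and odd under $\varphi(x)\mapsto\overline{\varphi(\bar x)}$. Its differential at $0$ is $\frac16\Im\sum_{k\geq1}\xi^{2k}\varphi(\xi^k)$.

Let $\varphi=t^2P(t\,\cdot)$, where $P=\sum P_ky^k$ and $t\in\C$ is small. The Taylor series of $B$ contains only monomials $t^m\bar t^{m'}$ with $m\equiv m'$ modulo $6$ and $m,m'\neq1$. Those of order less than $6$ are multiples of $|P_0|^2|t|^4$ and $|P_1|^2|t|^6$, and they vanish because $B$ is odd. Therefore
$$B(t^2P(t\,\cdot))=\Im\big(c(P)t^6\big)+O(|t|^7),\qquad c(P)=P_4+\text{a polynomial in }P_0,P_1,P_2 .$$

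In the coordinate $y$, we replace the atom at $a_j$ by masses $\mu_j'm_{j,k}$ at the points $a_j+t_jx_{j,k}$. Here $t_j=\delta e^{i\theta_j}$, $\mathbf x_j$ is close to $\mathbf x^0$, and $\mu_j'$ is close to $\frac{12}{77}\mu_j$. Let $\mu_j'P^j(y-a_j)\,dy^2$ be what remains of the new $q_\mu$ near $a_j$ after subtracting these seven double poles. It is given by a Cauchy integral on a fixed circle, so it is smooth in all the parameters, including at $\delta=0$.

We may assume that $c(P^j)\neq0$ at $\delta=0$. Indeed, passing to $f_\beta$ with $\beta=O((z-z_j)^6)$ at every atom does not change $q_\mu$, and among $P^j_0,\dots,P^j_4$ it changes only the last one, freely. With $\varphi_j=t_j^2P^j(t_j\,\cdot)$, the system \eqref{system} becomes
$$\eqref{moment},\qquad\mathbf x_j=\mathbf x(\varphi_j),\qquad\delta^{-6}B(\varphi_j)=0 .$$
At $\delta=0$ the last two equations read $\mathbf x_j=\mathbf x^0$ and $\Im(c(P^j)e^{6i\theta_j})=0$. By Step 2, this limit system has a solution at which it is a submersion in $(\mu_j',\mathbf x_j,\theta_j)$. The same is then true for small $\delta>0$, and \eqref{positive} persists.

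We have thus found an adapted stress $q$, with $J\ge7$ poles $z_j$ in $\D$, at which \eqref{system} is a submersion with respect to the masses and positions.

\step{4}{$q$ is a limit of generic stresses with $J$ poles.}
Choose $c\in\D$ with $q(c)\neq0$. The differential
$$\big((z-c)(1-\bar cz)\big)^{J-2}\prod_j\big((z-z_j)(1-\bar z_jz)\big)^{-1}dz^2$$
is real along $\Sp$ and does not vanish at the zeros of $q$. Adding a small real multiple of it, we may assume that the $2J-2$ zeros of $q$ in $\D$ are simple.

Let $\Sigma$ be the double cover of $\overline\D$ branched at these zeros. The form $\alpha=\sqrt q$ on $\Sigma$ has real residues, so $\Re\alpha$ defines a class in $H^1(\Sigma,\R)$. Every class is represented by a closed real form $\eta$ which is odd under the deck involution and vanishes near the zeros and poles of $\alpha$. For small $\eta$, the differential $(\alpha+\eta)^2$ is meromorphic for a nearby conformal structure on $\overline\D$. It is positive along $\Sp$ and has the same leading coefficients. After uniformization and reflection, it is a stress close to $q$. Avoiding countably many hyperplanes, we may thus assume that $\Re\int_\gamma\alpha\ne0$ for every nonzero $\gamma\in H_1(\Sigma,\Z)$.

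It follows that no vertical trajectory in $\D$ joins two distinct zeros, and that no closed one surrounds a zero. In either case the trajectory would lift to a loop on which $\Re\alpha=0$. This loop is not null homologous, because it meets exactly once the lift of a suitable arc from that zero to $\Sp$.

Each zero has three vertical rays. Suppose that none of them reaches $\Sp$. At most two of them form a loop, so one of them never ends at a zero. All the poles are surrounded by closed vertical trajectories. By the structure theorem for trajectories (\cite[Theorem 3.5]{Jenkins}, \cite[\S11]{Strebel}), this ray is dense in a domain $\mathcal M$ bounded by trajectories which join zeros. Vertical trajectories cross $\Sp$ transversally, so $\mathcal M\Subset\D$. Hence $\partial\mathcal M$ is a union of disjoint loops, and one of them has $\mathcal M$ on its inner side.

The third ray at the base point of this loop leaves on one side. On the other side, the nearby trajectories are closed. That side must be the outer one, so these closed trajectories surround a zero, which is a contradiction. The stress is therefore generic.

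\step{5}{Flattening.}
By a small change of $b(z_j)$ and $b'(z_j)$, we make the generic stress of Step 4 adapted to $f$. By the residue theorem its masses satisfy \eqref{moment}. It is equal to $q_\mu$, since a stress is determined by its polar parts.

Let $e^{i\theta_k}$ be the ends of its legs, let $\phi(\theta)=\arg(e^{i\theta}f'(e^{i\theta}))$, and let $\chi$ be a cutoff equal to $1$ near $0$. Define a holomorphic $\beta$ by $\Re\beta(0)=0$ and
$$\Im\beta(e^{i\theta})=-\sum_k\chi\Big(\frac{\theta-\theta_k}{s}\Big)\big(\phi(\theta)-\phi(\theta_k)\big).$$
Then $\beta\to0$ in $C^{1/2}(\overline\D)$ as $s\to0$. Let $A'\ne\Sp$ be a fixed union of arcs around the $e^{i\theta_k}$. We subtract from $\beta$ a small element of $\mathcal X_{A'}$ with the same $2$-jets at the poles. Then $f_0=f_\beta$ is flat on a neighborhood $A$ of the $e^{i\theta_k}$, and the stress is adapted to $f_0$.

All these changes are small, so \eqref{system} is still a submersion. It can therefore be solved for every $f$ near $f_0$. Simple zeros and their legs move continuously with the stress, and the proposition follows.
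\end{proof}

\subsection{From a stress to equilibria with large degrees}

\begin{prop}\label{sheets}
Let $f\in\mathcal F$ be flat on $A$. Let $q$ be an adapted generic stress, with poles $z_j\in\D$, whose legs end in the interior of $A$. Let $D\in\Z$. For every large $\lambda$ there are $\beta_\lambda\in\mathcal X_A$, with $\beta_\lambda\to0$, and an equilibrium in $f_{\beta_\lambda}(\D)$ for the data $\tau^D$ which consists of
\begin{itemize}[label={-}]
\item vortices of degree $\pm1$, whose number tends to infinity with $\lambda$;
\item one vortex at each $f_{\beta_\lambda}(z_j)$, of degree $(-1)^{n_j}n_j$ with $n_j\to+\infty$, at which $h_1=h_2=0$.
\end{itemize}
\end{prop}

\begin{proof}
After an automorphism of $\D$, the origin is not a pole and lies on no leg. Let $\gamma_k$ be the union of the $k$-th leg and its reflection across $\Sp$. These arcs are disjoint, and each is a vertical trajectory between two simple zeros. So $q$ has a square root $\alpha$ on their complement. It has the same real residue $\delta_j\ne0$ at $z_j$ and at $1/\bar z_j$.

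Let $\sigma_0=\frac2\pi\sqrt{1-x^2}\,dx$ on $[-1,1]$, and set
\begin{equation}\label{w0}
w_0(x)=-2\sqrt{x^2-1}=\int\frac{d\sigma_0(x')}{x-x'}-2x .
\end{equation}
Matching the primitives of $\alpha$ and $w_0\,dx$ gives a conformal coordinate $z=\chi_k(x)$ near $\gamma_k$ in which $\gamma_k=[-1,1]$ and $\alpha=m_kw_0\,dx$, with $m_k\in\R\setminus\{0\}$. In this coordinate the reflection is $x\mapsto-\bar x$, and $\D$ is the side $\Re x>0$. We fix thin filled ellipses $U\Subset U'$ with foci $\pm1$. We require that the sets $\chi_k(\overline{U'})$ be disjoint, avoid $0$, $\infty$ and the poles, and meet $\Sp$ only in the interior of $A$. By Liouville's theorem,
\begin{equation}\label{alpha}
\alpha=\sum_j\delta_j\Big(\frac{dz}{z-z_j}+\frac{dz}{z-1/\bar z_j}\Big)+\sum_km_k\int\frac{d\sigma_0(x')}{z-\chi_k(x')}\,dz,
\end{equation}
and $2\sum\delta_j+\sum m_k=0$.

We choose integers $d_j=\lambda\delta_j+O(1)$ of the form $(-1)^nn$ with $n>0$. We then choose even integers $M_k=\lambda m_k+O(1)$ with $2\sum d_j+\sum M_k=2D$. Let $\mathcal E\subset\mathcal X_A$ be a space of functions vanishing at the $z_j$, on which $\beta\mapsto(\beta'(z_j),\beta''(z_j))_j$ is an isomorphism onto $\C^{2J}$. All the estimates below are uniform for $\beta$ in a small ball of $\mathcal E$. By Schwarz reflection, $y_k=f_\beta\circ\chi_k$ extends to a holomorphic immersion near $\overline{U'}$.

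Let $G=(G_k)$ be a small family of functions in $H^\infty(U)$. Lemma \ref{onecut}, with $M=|M_k|$, associates to $G_k$ a set of points $x_{k,l}$. Let $\sigma_k$ be their empirical measure, and set
$$\omega=D\,d\log f_\beta'+\sum_jd_j\Big(\frac{dz}{z-z_j}+\frac{dz}{z-1/\bar z_j}\Big)+\sum_kM_k\int\frac{d\sigma_k(x')}{z-\chi_k(x')}\,dz .$$
Near $\gamma_k$ we write $\omega=\big(M_k\int\frac{d\sigma_k(x')}{x-x'}+H_k\big)dx$ with $H_k$ holomorphic, and we define
$$\mathcal T_k(G)=2x+\frac{H_k}{M_k}-\frac1{2|M_k|}\frac{y_k''}{y_k'} .$$
Let $G^*(x)=-\overline{G(-\bar x)}$. Since $2\sum d_j+\sum M_k=2D$ and $f_\beta$ is flat on $A$, we have $\mathcal T(G^*)=\mathcal T(G)^*$.

Suppose that $G=G^*=\mathcal T(G)$. The points $x_{k,l}$ are distinct and form mirror pairs, so exactly half of them correspond to points of $\D$. We put vortices of degree $\operatorname{sgn}M_k$ at those points, and vortices of degree $d_j$ at the $z_j$. By \eqref{psi}, $\omega=d\log(\psi\circ f_\beta)$. By \eqref{change} and \eqref{stieltjes}, the vortices of degree $\pm1$ are at rest.

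It remains to find this fixed point. The kernels
$$K_{kl}(x,x')=\frac{\chi_k'(x)}{\chi_k(x)-\chi_l(x')}-\frac{\mathbf 1_{k=l}}{x-x'}$$
are holomorphic near $\overline{U'}\times\overline{U'}$. Comparing $\omega$ with \eqref{alpha} and using \eqref{w0}, we get
\begin{equation}\label{T}
\mathcal T_k(G)=\sum_l\frac{m_l}{m_k}\int K_{kl}(\cdot,x')\,d(\sigma_l-\sigma_0)(x')+O(\lambda^{-1})\quad\text{in }H^\infty(U').
\end{equation}
Thus $\mathcal T$ is holomorphic and uniformly bounded from a fixed ball into a product of spaces $H^\infty(U')$. Moreover $\mathcal T(0)\to0$ as $\lambda\to\infty$.

\begin{cl}
For large $\lambda$, $\mathrm{Id}-\mathcal T'(0)$ has a uniformly bounded inverse.
\end{cl}

The operator $\mathcal T'(0)$ is compact. If the claim fails, there are unit vectors $\dot G^\lambda$ with $\dot G^\lambda-\mathcal T'(0)\dot G^\lambda\to0$ along a sequence. By Montel's theorem we may assume that $\dot G^\lambda\to\dot G\ne0$. By the Cauchy estimates in $G$, we may also assume that the corresponding variations of $\int\frac{d\sigma_k(x')}{x-x'}$ converge outside the compact set of Lemma \ref{onecut}. Their limits $v_k$ are $O(x^{-2})$ at infinity.

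We differentiate the last assertion of Lemma \ref{onecut} and let $\lambda\to\infty$. This shows that $w_0(v_k+\dot G_k)$ extends holomorphically to $U$. In particular $v_k$ extends to $\C\setminus[-1,1]$. By \eqref{T}, the form
$$\dot\alpha=\sum_l\frac{m_l}{2\pi i}\Big(\oint\frac{v_l(x')\,dx'}{z-\chi_l(x')}\Big)dz$$
equals $m_k(v_k+\dot G_k)\,dx$ near $\gamma_k$. It is regular elsewhere on the sphere. So it is a holomorphic differential on the hyperelliptic surface of $\sqrt q$, and its periods around all the cuts $\gamma_k$ vanish. These loops contain a full system of $a$-cycles, hence $\dot\alpha=0$. Then $v_k=-\dot G_k$ is entire, so it vanishes, and $\dot G=0$. This contradiction proves the claim.

\smallskip
The second derivatives of $\mathcal T$ are uniformly bounded near $0$. The inverse function theorem now gives a unique fixed point $G$ in a small ball. It is continuous in $\beta$ and tends to $0$ as $\lambda\to\infty$. By uniqueness, $G=G^*$.

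It follows that $\omega/\lambda\to\alpha$ on small circles around the $z_j$. In the coordinate $y=f_\beta(z)$, write
$$\alpha=\Big(\frac{\delta_j}{y-a_j}+c_{j,1}(\beta)+2c_{j,2}(\beta)(y-a_j)+\cdots\Big)dy .$$
At the $j$-th vortex, $(h_1,h_2)/\lambda$ converges to $(c_{j,1},c_{j,2})$, uniformly in $\beta$. The map $\beta\mapsto(c_{j,1},c_{j,2})_j$ vanishes at $0$ because $q$ is adapted to $f$. Its differential is invertible, by the computation \eqref{vary} with $(D,d_k)$ replaced by $(0,\delta_j)$. Brouwer's theorem gives $\beta_\lambda\to0$ for which all these $h_1$ and $h_2$ vanish.
\end{proof}

\subsection{Splitting a vortex of large degree}

Let $h\in H^\infty(\D_R)$ with $h(0)=0$. The vortices of $e^h\prod(y-a_k)^{d_k}$ are at rest if and only if $a$ is a critical point of the holomorphic function
$$W(a)=\sum_{k<l}d_kd_l\log(a_k-a_l)+\sum_kd_kh(a_k).$$
We then say that they are at rest in the external field $h$.

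\begin{prop}\label{split}
Let $n\ge9$. There are degrees $d_k\in\{-2,-1,1,3\}$ with sum $(-1)^nn$, and a polynomial
$$I(h)=(-1)^n(2n-1)h_{2n-1}+I_0(h_1,\dots,h_{2n-2}),$$
with the following property. Let $h^0\in y^3H^\infty(\D_R)$ satisfy $I(h^0)\ne0$. For small $\delta>0$ there is a continuous map $h\mapsto(a^\delta,\theta_1^\delta,\theta_2^\delta)$, on a fixed neighborhood of $h^0$ in $y^3H^\infty(\D_R)$, such that the points $a_k^\delta$ are distinct and at rest in the external field $h+\theta_1^\delta y+\theta_2^\delta y^2$. These maps tend to $0$ uniformly as $\delta\to0$.
\end{prop}

The building blocks are known. The centered polygons appear in \cite{OS}, and the core is obtained by a Darboux transformation, as in \cite{KWCC,LY}.

\begin{proof}
\step{1}{The core.}
The function $\psi_0=y(y^2-1)^{-2}$ solves $\psi''=V\psi$ with $V=6(y-1)^{-2}+6(y+1)^{-2}$. So does
$$\Psi_4=7\psi_0\int_1^y\psi_0^{-2}=\frac{(y-1)^3\,(y^3+5y^2+\frac{47}5y+7)}{(y+1)^2}=y^4\Big(1-\frac{18}{5y^2}+O(y^{-3})\Big).$$
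Since $V$ has no residue, the five vortices $x^0_k$ of $\Psi_4$ are at rest in the zero field. Their degrees are $3,1,1,1,-2$. They satisfy $\sum d_kx_k^0=0$ and $\sum_{k<l}d_kd_l=0$.

Near $-1$ we have $\Psi_4=\psi_0\,(c+O((y+1)^5))$ with $c\ne0$. The residue of $\psi_0^2$ at $-1$ is nonzero, because $\psi_0^2$ has a constant sign on $i\R$. Hence
\begin{equation}\label{P4}
\operatorname{Res}_{-1}\Psi_4^2\ne0 .
\end{equation}

The kernel of the Hessian of $W$ at $x^0$ consists only of translations and complex dilations. Indeed, modulo these, an element of the kernel fixes the points $\pm1$. The corresponding variation of $\Psi_4''/\Psi_4$ has no pole and decays, so it is zero. Then $\dot\Psi_4$ solves $\psi''=V\psi$ and vanishes at $1$, so it is a multiple of $\Psi_4$. It is $O(y^3)$ at infinity, hence zero.

We let the \emph{shape} $x$ of the core vary in an affine $3$-plane through $x^0$ which lies in $\{\sum d_kx_k=0\}$ and is transversal to $\C x^0$. On this plane, $x^0$ is a nondegenerate critical point.

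\step{2}{Reduction to the scales.}
We arrange the vortices in levels $4\le j\le n$, with complex scales $t_j$. Level $4$ is the core, placed at $t_4x$. For $j\ge5$, level $j$ is a ring of $2j-1$ vortices of degree $(-1)^j$, placed at
$$t_j\exp\Big(\frac{2\pi il}{2j-1}+\xi_l\Big),\qquad\sum_l\xi_l=0 .$$
We call $\xi$ the shape of the ring. The levels up to $j$ have total degree $(-1)^jj$. We set
$$t=t_4,\qquad s_j=t_j^{2j-1}\ \ (j\ge5),\qquad r_j=t_j/t_{j+1}\ \ (j<n),\qquad r_n=t_n .$$

The coefficient of $\log t_j$ in $W$ is zero. For the core this was noted in Step 1, and for a ring it equals $\binom{2j-1}2-(j-1)(2j-1)$. Hence $W$ is holomorphic in the shapes, in $h$ and in $r=(r_4,\dots,r_n)$ near $r=0$.

At $r=0$ the levels decouple. Up to a constant, ring $j$ contributes
$$\sum_{l<l'}\log\sinh\Big(\frac{\pi i(l-l')}{2j-1}+\frac{\xi_l-\xi_{l'}}2\Big).$$
This is critical at $\xi=0$. Its Hessian there is a sum of positive multiples of $(\xi_l-\xi_{l'})^2$, so it is nondegenerate. By the implicit function theorem we solve the equations for all the shapes, and we obtain a holomorphic function $F(r,h)$. It remains to solve
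\begin{equation}\label{reduced}
\partial_{t_j}F=0\quad(4\le j\le n),\qquad\sum_kd_kh'(a_k)=0 .
\end{equation}
The last equation corresponds to translating the whole configuration.

\step{3}{The leading terms of $F$.}
The coefficient of $r^w=\prod r_j^{w_j}$ in $F$ is a polynomial in the $h_m$, homogeneous of weight $w_n$ when $h_m$ has weight $m$. For $j\geq5$, multiplying $t_j$ by a $(2j-1)$-th root of unity only relabels a ring. So the monomials which occur satisfy $w_j\equiv w_{j-1}$ modulo $2j-1$.

For such a monomial, write $w_4=9k+m$ with $0\le m\le8$. Set $w_4'=m$, $w_j'=w_j$ for $j\ge5$, and
$$N_J=\sum_{j=5}^J\frac{w_j'-w_{j-1}'}{2j-1}\in\Z .$$
Summation by parts gives $N_J\ge-m/9$, hence $N_J\ge0$. Moreover
\begin{gather}
r^w=\Big(\frac{t^9}{s_5}\Big)^kt^m\,s_n^{N_n}\prod_{J=5}^{n-1}\Big(\frac{s_J}{s_{J+1}}\Big)^{N_J},\label{monomial}\\
m+(2n-1)N_n-2\sum_{J<n}N_J=w_n\ge0.\label{weight}
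\end{gather}

We work at the scales
$$t=\delta^{n-3}\,\hat t,\qquad s_j=\delta^{2n-1+5(n-j)}\,\hat s_j,$$
with $\hat t$ and the $\hat s_j$ in small disks of $\C\setminus\{0\}$. Then $t^9/s_5$, $t^2s_J/s_{J+1}$ and $s_n$ are all of order $\delta^{2n-1}$. Every $r_j$ is of the order of a positive power of $\delta$. Also $s_J/s_{J+1}\to0$, and $t^3=o(\delta^{2n-1})$ because $n\ge9$.

If $k+N_n\ge1$, the monomial \eqref{monomial} is $o(\delta^{2n-1})$ unless it is $t^9/s_5$ or $s_n$. If $k=N_n=0$, then by \eqref{weight} it is $o(\delta^{2n-1})$ unless it is $1$, $t$, $t^2$ or $t^2s_J/s_{J+1}$. The monomial $t$ does not occur, since $\sum d_kx_k=0$ for the core. Therefore
\begin{equation}\label{toda}
F=\text{const}+c_4\frac{t^9}{s_5}+\sum_{J=5}^{n-1}c_J\frac{t^2s_J}{s_{J+1}}+I(h)s_n+(c_nh_2+c'h_1^2)\,t^2+o(\delta^{2n-1}),
\end{equation}
with constants $c_J$ and $c'$. By the Cauchy estimates this expansion can be differentiated in $\hat t$, $\hat s$ and $h$. Since $\partial F/\partial h_m=\sum d_ka_k^m$, the polynomial $I$ has the stated form.

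\step{4}{The constants $c_4,\dots,c_n$ are nonzero.}
When $r_J=0$, the levels up to $J$ decouple from the outer levels and from $h$. With their shapes evaluated at $r_J=0$, set
$$\Psi_J(y)=\prod_{\text{levels}\,\le J}(y-a_k/t_J)^{(-1)^Jd_k}.$$
This depends only on $r_4,\dots,r_{J-1}$, and it agrees with Step 1 for $J=4$. Let $P_J$ be the sum of the residues of $\Psi_J^2$ in $\C$.

Let $J<n$, $M=2J+1$ and $r_{J+1}=0$. Denote by $x_l$ the zeros of $\Psi=\Psi_{J+1}$ on its outer ring. The shape equations say that $\Lambda=x_l\partial_{x_l}W$ does not depend on $l$, and then $M\Lambda=-r_J\partial_{r_J}F$. As $r_J\to0$ we have $\Psi\to y^{-J}(y^M-1)$, so
$$\sum_l\operatorname{Res}_{x_l}\Psi^{-2}=-\sum_l\frac{2\Lambda}{x_l\Psi'(x_l)^2}=-\frac{2\Lambda}M\,(1+o(1)).$$
The other residues of $\Psi^{-2}$ add up to $r_J^M(P_J+o(1))$, and the total is zero. Hence
\begin{equation}\label{coef}
\text{the coefficient of $r_J^{M}$ in }F|_{r_{J+1}=0}\text{ is }-\tfrac M2P_J .
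\end{equation}
By \eqref{P4}, $c_4\ne0$.

For the other constants we compute modulo the ideal generated by the $r_j^3$. Set
$$\pi_J=(r_4\cdots r_{J-1})^2,\qquad\eta_4=-\frac{18}5,\qquad\eta_J=\frac{2J+1}{2J-3}\,\eta_{J-1}.$$
We claim that for $J\ge5$ and $|y|>1/2$,
\begin{equation}\label{PsiJ}
\Psi_J\equiv y^J(1+\eta_J\pi_Jy^{-2})-y^{1-J}(1-\eta_{J-1}\pi_Jy^{-2}).
\end{equation}
By the symmetry of ring $J$, the inner shapes depend on $r_{J-1}$ only through $r_{J-1}^{2J-1}$. By Step 1 or by induction, the factor of $\Psi_J$ coming from the inner levels is therefore congruent to
$$r_{J-1}^{1-J}\,\Psi_{J-1}(y/r_{J-1})^{-1}\equiv y^{1-J}(1-\eta_{J-1}\pi_Jy^{-2}).$$
The right-hand side of \eqref{PsiJ} is congruent to this factor times the polynomial $y^{2J-1}+(\eta_J+\eta_{J-1})\pi_Jy^{2J-3}-1$. It also satisfies
$$\Psi''\equiv\big(J(J-1)y^{-2}-2(2J+1)\eta_{J-1}\pi_Jy^{-4}\big)\Psi .$$
So the roots of that polynomial are at rest modulo the ideal, and their product is $1$. Since the Hessian of the ring is nondegenerate, they agree with the ring modulo the ideal. This proves \eqref{PsiJ}.

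It follows that $P_J\equiv-2(\eta_J-\eta_{J-1})\pi_J$. Since $t^2s_J/s_{J+1}=\pi_Jr_J^{2J+1}$, formula \eqref{coef} gives $c_J=(2J+1)(\eta_J-\eta_{J-1})\ne0$ for $5\le J<n$. Finally $t^2=\pi_nr_n^2$ and $\partial F/\partial h_2=\sum d_ka_k^2$, so \eqref{PsiJ} with $J=n$ gives $c_n=-2(-1)^n\eta_n\ne0$.

\step{5}{Conclusion.}
We write $c_nh_2+c'h_1^2=\delta^5\gamma$. We solve \eqref{reduced} at $\hat t=1$ for the unknowns $(h_1,\hat s,\gamma)$, the rest of $h$ being a parameter close to $h^0$. As $\delta\to0$, the normalized equations converge to the following system.
\begin{itemize}[label={-}]
\item The last equation of \eqref{reduced} becomes $h_1=0$.
\item The equations for $t_5,\dots,t_n$ say that the $n-3$ numbers $c_4/\hat s_5$, $c_J\hat s_J/\hat s_{J+1}$ and $I\hat s_n$ have a common value $E$.
\item The equation for $t$ becomes $(2n-1)E+2\gamma=0$.
\end{itemize}
Each root of $E^{n-3}=I\prod_{J<n}c_J\ne0$ determines a solution. At this solution, the Hessian in the variables $\log\hat s_j$ is $E$ times the tridiagonal matrix with entries $-1,2,-1$, which is invertible. The limit system is thus nondegenerate, and the implicit function theorem solves \eqref{reduced} for small $\delta$. The points are distinct because $r\to0$. The numbers $\theta_1^\delta=h_1$, $\theta_2^\delta=h_2$ and all the $a_k^\delta$ tend to $0$, uniformly in the parameter.
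\end{proof}

\subsection{From equilibria to solutions}

The next result is a Lyapunov-Schmidt reduction in the spirit of \cite{PR,dPKM}. Those references treat the degrees $\pm1$, so we give a proof.

\begin{prop}\label{glue}
Let $(a_k^0,d_k)$ be a nondegenerate equilibrium for smooth data $g$ on a smooth simply connected domain, with $1\le|d_k|\le3$. For small $\eps$, \eqref{GL} has solutions which satisfy (i)--(iii) of Theorem \ref{main} at the points $a_k^0$.
\end{prop}

\begin{proof}
\step{1}{An approximate solution.}
Let $|a-a^0|\le\eps^{1/2}$. Let $u_*$ be the corresponding canonical harmonic map and $\mathbf j=\nabla\arg u_*$, so that $\operatorname{div}\mathbf j=0$. Let $r$ be the distance to $\{a_1,\dots,a_N\}$. In polar coordinates at $a_k$, we have $u_*=e^{i(d_k\theta+\varphi_k)}$ with $|\nabla\varphi_k|\le C(\eps^{1/2}+r)$.

We set $u_0=\varrho\,u_*$, where
$$\varrho=\rho_{d_k}(r/\eps)\ \text{ for }|y-a_k|\le\eps^{1/2},\qquad\varrho=1-\tfrac12\eps^2\chi_\eps|\mathbf j|^2\ \text{ for }r\ge2\eps^{1/2},$$
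and we interpolate with a radial cutoff in between. Here $\chi_\eps$ is a standard cutoff which vanishes on $\partial\Omega$ and equals $1$ outside the boundary layer $\Lambda_\eps$ of width $\eps$.

Let $\mathcal S(u)=-\Delta u-\eps^{-2}(1-|u|^2)u$. Then $\mathcal S(u_0)=(e_1+ie_2)u_0$, with
$$e_1=-\frac{\Delta\varrho}\varrho+|\mathbf j|^2-\frac{1-\varrho^2}{\eps^2},\qquad e_2=-\frac{2\,\mathbf j\cdot\nabla\varrho}\varrho .$$
For $r\le2\eps^{1/2}$, the equation and the asymptotics of $\rho_d$ give
$$|e_1|+|e_2|\le\frac{C\eps^{1/2}}r,\qquad\varrho|e_1|\le\frac{C\eps^{1/2}}{r+\eps},\qquad\varrho|e_2|\le\frac{C\eps^{5/2}}{(r+\eps)^3}.$$
For $r\ge2\eps^{1/2}$ we have $|e_1|\le C(\eps^2r^{-4}+\mathbf 1_{\Lambda_\eps})$ and $|e_2|\le C(\eps^2r^{-3}+\eps\mathbf 1_{\Lambda_\eps})$. Hence
\begin{equation}\label{error}
\eps\|\varrho e_1\|_{L^2}+\|\varrho e_2\|_{L^{20/19}}\le C\eps^{7/5},\qquad\|e_1\|_{L^{3/2}}+\|e_2\|_{L^{3/2}}\to0 .
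\end{equation}

\step{2}{The linearized operator.}
Fix $R$ large and let $B_k$ be the disk of radius $R\eps$ centered at $a_k$. For $\phi\in H^1_0(\Omega,\C)$, write $\phi=u_0v$ with $v=v_1+iv_2$ outside these disks. Let $c_k$ be the mean of $v_2$ on $\partial B_k$, and let $\phi_k=\phi-ic_ku_0$. We use the norm
$$\|\phi\|_\eps^2=\int_{\Omega\setminus\bigcup B_k}\big(|\nabla v|^2+\eps^{-2}v_1^2\big)+\sum_k\int_{B_k}\big(|\nabla\phi_k|^2+\eps^{-2}|\phi_k|^2\big).$$
Extend $v$ to $B_k$ as $ic_k$ plus a cutoff of $\phi_k/u_0$ which vanishes on $\frac12B_k$. The Sobolev inequality for this extension gives, for all $p<\infty$,
\begin{equation}\label{sob}
\|\phi\|_{L^p}+\eps^{2/p}|c_k|+\eps^{-1}\|u_0\cdot\phi\|_{L^2}\le C_p\|\phi\|_\eps .
\end{equation}
By \eqref{error} and the identity $u_0\cdot\phi=u_0\cdot\phi_k$, the dual norm of $\mathcal S(u_0)$ is $O(\eps^{7/5})$.

Let $\chi\ge0$ be a nonzero radial cutoff supported in $\D$. Set
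$$Z_{k,l}=e^{i\varphi_k(a_k)}(\chi\,\partial_lU_{d_k})\Big(\frac{\cdot-a_k}\eps\Big),$$
and let $H\subset H^1_0$ be the $L^2$ orthogonal complement of these functions. Let $L=\mathcal S'(u_0)$.

\begin{cl}
For small $\eps$, $L:H\to H^*$ has a uniformly bounded inverse.
\end{cl}

The operator $L$ is symmetric. If the claim fails, there is a sequence $\eps\to0$ with $\phi\in H$, $\|\phi\|_\eps=1$ and $L\phi\to0$ in $H^*$. The functions $e^{-i\varphi_k(a_k)}\phi_k(a_k+\eps\,\cdot)$ are bounded in $H^1_{loc}(\R^2)$. We have $L(iu_0)=i\mathcal S(u_0)$. After the same rescaling, $\eps^2\mathcal S(u_0)$ and $u_0-U_{d_k}$ are locally $O(\eps^{3/2})$. By \eqref{sob}, the constants $c_k$ therefore disappear in the limit, both from the equation and from the orthogonality conditions.

By elliptic estimates, a subsequence converges strongly in $H^1_{loc}$ to a function $\Phi$. With $U=U_{d_k}$, it satisfies
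$$L_{d_k}\Phi=\sum_l\lambda_l\,\chi\,\partial_lU,\qquad\int\chi\,\Phi\cdot\partial_lU=0,\qquad\int_{r>R}\Big|\nabla\frac\Phi U\Big|^2+\Big(\Re\frac\Phi U\Big)^2<\infty,$$
and $\Im(\Phi/U)$ has mean zero on $\{r=R\}$. We test the equation with $\partial_lU$ cut off at radius $T$. The resulting error is at most $CT^{-3}\int_{T<r<2T}|\Phi|=O(T^{-1}\sqrt{\ln T})$. So $\lambda_l=0$.

Each angular Fourier component of $\Phi/U$, multiplied by $U$, then solves $L_{d_k}\Phi=0$, and we check that it is bounded. For nonzero frequencies, and for the real part of the zero frequency, this follows from the finiteness of the integral above. The imaginary part $\vartheta$ of the zero frequency solves $(r\rho_{d_k}^2\vartheta')'=0$, so it is constant by regularity at the origin. Theorem \ref{nondeg} and the three normalizations give $\Phi=0$.

Let $\zeta_k$ be a cutoff equal to $1$ on $B_k$ and supported in $2B_k$. Set $\tilde\phi=\phi-\sum\zeta_k\phi_k$. By the strong convergence to $0$, we have $\|\tilde\phi\|_\eps\to1$ and $\langle L\tilde\phi,\tilde\phi\rangle=\langle L\phi,\phi\rangle+o(1)\to0$. Now $\tilde\phi=u_0v$ with $v=ic_k$ on $B_k$, and integration by parts gives
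$$\langle L\tilde\phi,\tilde\phi\rangle=\int\varrho^2\Big(|\nabla v|^2+4v_1\,\mathbf j\cdot\nabla v_2+\frac{2\varrho^2}{\eps^2}v_1^2\Big)+O\Big(\int(|e_1|+|e_2|)|\tilde\phi|^2\Big).$$
The last term tends to $0$ by \eqref{error} and \eqref{sob}. Outside the $B_k$ we have $|\mathbf j|\le C/(R\eps)$. So for $R$ large the first term is at least $c\|\tilde\phi\|_\eps^2$, with $c>0$. This contradiction proves the claim.

\step{3}{The nonlinear problem.}
We have
$$\mathcal S(u_0+\phi)=\mathcal S(u_0)+L\phi+\eps^{-2}\big(|\phi|^2u_0+2(u_0\cdot\phi)\phi+|\phi|^2\phi\big).$$
By \eqref{sob}, the last term is $C\eps^{1/3}$-Lipschitz from the ball $\|\phi\|_\eps\le\eps^{4/3}$ to the dual space. The contraction principle gives $\phi\in H$ in this ball, continuous in $a$, such that $u=u_0+\phi$ solves $\mathcal S(u)=\sum\lambda_{k,l}Z_{k,l}$.

Let $\eta_k$ be fixed cutoffs with disjoint supports in $\Omega$, with $\eta_k=1$ near $a_k^0$. With the tensor \eqref{tensor},
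$$\int\eta_k\,\mathcal S(u)\cdot\partial_lu=\sum_m\int T_{lm}(u)\,\partial_m\eta_k=\sum_m\int T_{lm}(u_*)\,\partial_m\eta_k+O(\eps^{4/3}).$$
The vector formed by the last integrals, for $l=1,2$, is a fixed nonzero multiple of the conjugate of $\operatorname{Res}_{a_k}(\psi'/\psi)^2=2d_kh_1$. By nondegeneracy and Brouwer's theorem, all the left-hand sides vanish for some $a$ with $|a-a^0|\le\eps^{1/2}$.

For this $a$ we have $\sum_m\lambda_{k,m}\int Z_{k,m}\cdot\partial_lu=0$. After rescaling at $a_k$, $u$ converges in $H^1_{loc}$ to a rotation of $U_{d_k}$. The matrix $\int\chi\,\partial_mU_{d_k}\cdot\partial_lU_{d_k}$ is positive definite. So $\lambda_{k,m}=0$, and $u$ solves \eqref{GL}.

The rescaled convergence is then smooth, and (ii) follows because $d_k\neq0$. By \eqref{sob}, $\|\nabla\phi\|_{L^2}=O(\eps)$ and $\||u|^2-\varrho^2\|_{L^2}=O(\eps^2)$. Thus (i) and (iii), which hold for $u_0$, also hold for $u$.
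\end{proof}

\subsection{Final arguments}

Let $f_0$ and $A$ be given by Proposition \ref{stress}. Let $\mathcal U$ be a small open neighborhood of $0$ in $\mathcal X_A$. Then Proposition \ref{sheets} applies to $(f_0)_\beta$ for every $\beta\in\mathcal U$.

For $D\ge0$ and $N\ge1$, let $\mathcal U_{D,N}$ be the set of $\beta\in\mathcal U$ such that $(f_0)_\beta(\D)$ carries a nondegenerate equilibrium for the data $\tau^D$, with at least $N$ vortices, all of degree in $\{-2,-1,1,3\}$. This set is open by the implicit function theorem.

\begin{cl}
$\mathcal U_{D,N}$ is dense in $\mathcal U$.
\end{cl}

\begin{proof}
We start from any element of $\mathcal U$ and apply Proposition \ref{sheets}. We take $\lambda$ so large that there are at least $N$ simple vortices and that $n_j>\max(9,3D)$. Call $f$ the resulting uniformization. We make three further perturbations of the form $f\mapsto f_\beta$, each with $\beta\in\mathcal X_A$ arbitrarily small.

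First we take $\beta$ vanishing to order $2n_j-1$ at $z_j$, and to order $2$ at the simple vortices. This preserves the conclusions of Proposition \ref{sheets}. In \eqref{vary}, the factor for $h_{2n_j-1}$ is $D\pm\frac12\neq0$. We may thus assume that $I(h)\ne0$ at each large vortex.

Next, by \eqref{vary}, there is a finite dimensional space $\mathcal E\subset\mathcal X_A$ on which the following map has an invertible differential at $0$. It sends $\beta$ to the coefficients $h_1$ at the simple vortices and $(h_1,h_2)$ at the large ones.

We replace the $j$-th large vortex by vortices at the points $f_\beta(z_j)+\zeta_{j,l}$, with the degrees of Proposition \ref{split}. By \eqref{psi}, their external field $h^j\in H^\infty(\D_R)$, centered at $f_\beta(z_j)$, is smooth in $(\beta,\zeta)$. At $\zeta=0$ it is the field of the large vortex. So the map
$$(\beta,\zeta)\longmapsto\big(\zeta,\ (h_1^j,h_2^j)_j,\ (h_1\text{ at the simple vortices})\big)$$
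vanishes at the origin and has an invertible differential there. We want it to equal $\big((a^\delta)_j,(\theta_1^\delta,\theta_2^\delta)_j,0\big)$, where the maps of Proposition \ref{split} are evaluated at $h^j-h_1^jy-h_2^jy^2$. These maps are continuous and tend to $0$ uniformly. Brouwer's theorem gives a small solution for small $\delta$. It is an equilibrium with degrees in $\{-2,-1,1,3\}$.

Finally, let $z_k\in\D$ now denote the positions of all its vortices. By \eqref{change} and \eqref{psi}, the equilibrium equations have the form
$$(D-d_k/2)\,b(z_k)+\Theta_k(z_1,z_2,\dots)=0,$$
where $\Theta_k$ does not depend on $f$. Since $D\ge0$, no $d_k$ equals $2D$. We choose $\beta$ with $\beta'(z_k)=0$ and $(D-d_k/2)\beta''(z_k)=1$. Passing to $f_{s\beta}$ keeps the solution and adds $s\,\mathrm{Id}$ to the Jacobian matrix. This matrix is invertible for small $s\ne0$.
\end{proof}

By Baire's theorem, some $\beta\in\mathcal U$ belongs to all the $\mathcal U_{D,N}$. On $(f_0)_\beta(\D)$, Proposition \ref{glue} gives the solutions required in Theorem \ref{main} for all $D\ge0$. Their complex conjugates give those for $D<0$. This domain is exceptional and arbitrarily $C^1$ close to $\Omega$, and the proof of Theorem \ref{dich} is complete.

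\section{Domains which are not conformally starshaped}

We now deduce Theorem \ref{main} from Theorem \ref{dich}.

\begin{prop}\label{radial}
Let $F$ be univalent on $\D$, and assume that $F(\D_r)$ is conformally starshaped for a sequence $r\to1$. Then $F'$ has a finite nonzero radial limit at almost every point of $\Sp$.
\end{prop}

\begin{proof}
We pull the vector fields in \eqref{cs} back to $\D$ by $F(r\,\cdot)$. They take the form $Y_r=c_r-\bar c_rz^2+zp_r$ with $\Re p_r>0$. We normalize them by $|c_r|+|p_r(0)|=1$. A subsequence converges locally uniformly to $Y=c-\bar cz^2+zp\not\equiv0$. Both $p$ and $P=Y'+YF''/F'$ have nonnegative real part.

So $Y$ and $P$ belong to the Nevanlinna class. They have finite radial limits almost everywhere, and those of $Y$ are almost everywhere nonzero. Along such a radius, the logarithmic derivative of $YF'$, which is $P/Y$, is bounded near the end. Hence $YF'$ has a finite nonzero limit, and so does $F'$.
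\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Analytic domains are dense, so it is enough to approximate $f(\D)$ when $f$ is univalent near $\overline\D$. For small $c>0$, define $\phi_c$ by
$$\phi_c(0)=0,\qquad\log\phi_c'=c\sum_{k\ge0}z^{2^k}.$$
Then $(1-|z|^2)|\phi_c''/\phi_c'|\le Cc\le1$, so $\phi_c$ is univalent by Becker's criterion \cite[Theorem 1.11]{Pom}. Also $|\phi_c'|\le(1-|z|)^{-Cc}$. Hence $\phi_c$ is continuous on $\overline\D$ and tends uniformly to the identity as $c\to0$.

By the high indices theorem \cite[Theorem 114]{Hardy}, a power series with Hadamard gaps has a finite radial limit only where it converges. So $\log\phi_c'$ has no finite radial limit. We apply Proposition \ref{radial} to $F=f\circ\phi_c$. For $r$ close to $1$, the analytic domain $F(\D_r)$ is not conformally starshaped. It is $C^0$ close to $f(\D)$, and by Theorem \ref{dich} it is a $C^1$ limit of exceptional domains.
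\end{proof}

\textbf{Open question:} our proof perturbs the domain and gives no rate. Does \eqref{bound} fail on the domains $F(\D_r)$ themselves, and how fast can the potential energy grow as $\eps\to0$?

\appendix
\section{Technical lemmas}

\begin{lem}\label{interp}
Let $A\subsetneq\Sp$ be closed. Any finite jets at finitely many points of $\D$ are the jets of some $\beta\in\mathcal X_A$.
\end{lem}

\begin{proof}
Let $\ell$ be a real linear functional of these jets which vanishes on $\mathcal X_A$. The space $\mathcal X_A$ contains the real constants. It also contains the functions $i\int\frac{\zeta+z}{\zeta-z}\chi(\zeta)|d\zeta|$ for real $\chi\in C_c^\infty(\Sp\setminus A)$. So $\ell\big(i\frac{\zeta+z}{\zeta-z}\big)=0$ for $\zeta$ in an arc, and by analyticity for all $\zeta\in\Sp$. Taking Fourier coefficients in $\zeta$, we see that $\ell$ vanishes on all polynomials. Hence $\ell=0$.
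\end{proof}

The second lemma is a complex perturbation of the electrostatic description, due to Stieltjes, of the zeros of the Hermite polynomials $H_M$. We use the notation \eqref{w0}.

\begin{lem}\label{onecut}
Let $U$ be the interior of an ellipse with foci $\pm1$. There are $\eta>0$ and a closed Jordan domain $K\subset U$ containing $[-1,1]$ with the following property. For every large $M$, there is a holomorphic map $G\mapsto(x_1,\dots,x_M)$ from the ball $\|G\|_{H^\infty(U)}<\eta$ to $M$-tuples of distinct points of $K$, such that
\begin{equation}\label{stieltjes}
\frac1M\sum_{l'\ne l}\frac1{x_l-x_{l'}}=2x_l-G(x_l).
\end{equation}
For $G=0$, the empirical measure $\sigma=\frac1M\sum\delta_{x_l}$ converges to $\sigma_0$ as $M\to\infty$. Replacing $G$ by $-\overline{G(-\bar x)}$ replaces $x_l$ by $-\bar x_{M+1-l}$. Finally, if $w=\int\frac{d\sigma(x')}{x-x'}-2x+G$, then $w^2+w'/M$ is holomorphic in $U$.
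\end{lem}

\begin{proof}
Let $\Gamma$ be the curve $x=\cosh(\rho+i\theta)$, where $\rho=\rho_0-s|\sin2\theta|$ and $0<s\ll\rho_0\ll1$. Let $K$ be the closed region that it bounds. Let $\Gamma'\subset U$ be an ellipse around $K$, with real points $x_\pm$. We consider the four paths which start at $x_\pm$, follow the real axis to $\Gamma$, and then follow a quarter of $\Gamma$. They cover $\Gamma$, and along them
\begin{equation}\label{progress}
\Re(w_0\,dx)\ge c\,|dx|,\qquad c>0 .
\end{equation}
This is clear on the real axis. On the quarter $0\le\theta\le\pi/2$ we have
$$\Re(w_0\,dx)=\big(\sinh2\rho\,\sin2\theta+2s\cos2\theta\,(\cosh2\rho\,\cos2\theta-1)\big)\,d\theta,$$
which is positive for small $s$. The other quarters follow by symmetry.

Let distinct points $x_l\in K$ solve \eqref{stieltjes}. Set $\epsilon=\eta+1/M$ and $P=G-2x$. A partial fraction expansion gives
\begin{equation}\label{riccati}
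w^2+\frac{w'}M=V:=P^2+\frac{P'}M+2\int\frac{P(x)-P(x')}{x-x'}\,d\sigma(x').
\end{equation}
The function $V$ is holomorphic in $U$, which is the last assertion of the lemma. Moreover $V=w_0^2+O(\epsilon)$ on and inside $\Gamma'$.

On $\Gamma'$ the derivative $w'$ is bounded, so $w=\pm w_0+O(\epsilon)$ there. The sign is $+$, because both $w$ and $w_0$ have integral $2\pi i$ over $\Gamma'$. Along the four paths, parametrized by arclength $\ell$, \eqref{progress} and \eqref{riccati} give
$$\frac1M\frac{d}{d\ell}|w-w_0|\le-2c\,|w-w_0|+|w-w_0|^2+C\epsilon .$$
Hence $w=w_0+O(\epsilon)$ on these paths if $\epsilon$ is small. In particular no $x_l$ lies on $\Gamma$.

Let $\dot x$ be in the kernel of the linearization of \eqref{stieltjes}, with $G$ fixed. Set $v=\frac1M\sum\dot x_l(x-x_l)^{-2}$ and $m=\sup_\Gamma|v|$. By the maximum principle, $|v|\le m$ outside $K$. Linearizing \eqref{riccati}, we get
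$$2wv+\frac{v'}M=\frac1{\pi i}\oint_\Gamma\frac{G(x)-G(x')}{x-x'}\,v(x')\,dx'=O(\epsilon m).$$
Since $v'(x_\pm)=O(m)$, it follows that $v(x_\pm)=O(\epsilon m)$. Integrating along the four paths as before gives $m\le C\epsilon m$. So $v=0$ and $\dot x=0$.

For fixed $M$, the points cannot collide along a sequence of solutions. Suppose that exactly $p\ge2$ of them, including $x_1$, have the same limit. We multiply their equations by $x_l-x_1$ and add. This gives $p(p-1)/(2M)\to0$, which is absurd.

Thus the set of solutions $(G,x)$ with $x_l\in K$ projects properly and locally biholomorphically onto the ball $\|G\|<\eta$. This projection is a covering, and it is trivial because the ball is simply connected. For $G=0$, the ordered zeros of $H_M(\sqrt{2M}\,x)$ solve \eqref{stieltjes}. They are symmetric, they lie in $K$ for large $M$, and their empirical measure converges to $\sigma_0$. We take the sheet through this solution. The symmetry statement follows from the uniqueness of that sheet.
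\end{proof}

\end{document}
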